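# Chordal Vertex Deletion in single-exponential time and within a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chordal Vertex Deletion asks for a smallest vertex set whose removal makes a graph chordal. We give a deterministic $2^{O(k)}n^{O(1)}$-time algorithm, where $k$ is the solution size, and a polynomial-time $40$-approximation for the weighted problem. The best previous bounds were $2^{O(k\log k)}n^{O(1)}$ and $O(\log^2 n)$. Both results answer open questions.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *chordal* if it has no hole. A *solution* of an $n$-vertex graph $G=(V,E)$ is a set $S\subseteq V$ such that $G-S$ is chordal.

### Previous results

Marx [15] proved that finding a solution of size at most $k$ is fixed-parameter tractable. The best known running time, $2^{O(k\log k)}n^{O(1)}$, is due to Cao and Marx [6]. Whether $2^{O(k)}n^{O(1)}$ is possible has remained open. In November 2026, Guillemot [11] made partial progress. Given a solution $X$ of size $k+1$, he solves the disjoint compression problem in time $(L+1)^{3k}n^{O(1)}$, where $L$ is the length of a longest induced path in $G-X$.

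For approximation, Jansen and Pilipczuk [12] obtained a ratio polynomial in the optimum, and Kim and Kwon [14] obtained $O(\mathrm{opt}\log \mathrm{opt})$. Agrawal, Lokshtanov, Misra, Saurabh and Zehavi [1] obtained $O(\log^2 n)$, also with weights, and asked whether a constant is possible. Ahn, Kim and Lee [2] achieved a constant for deletion to ptolemaic graphs, a subclass of chordal graphs. They noted that even $O(\log n)$ was unknown for chordal graphs.

### New results

**Theorem 1.** Given $G$ and $k$, one can find a solution of size at most $k$, or decide that none exists, in deterministic time $109^k n^{O(1)}$ and polynomial space. A randomized algorithm with one-sided error takes time $40^k n^{O(1)}$.

**Theorem 2.** Chordal Vertex Deletion with nonnegative rational vertex weights has a deterministic polynomial-time $40$-approximation.

Both theorems are optimal up to the constants. Replace every edge $uv$ of a graph by two new vertices adjacent to $u$ and $v$. The minimum solution size of the result is the vertex cover number of the original graph. So the Exponential Time Hypothesis excludes time $2^{o(k)}n^{O(1)}$, and there is no PTAS unless P = NP.

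### Approach and credit

We start from the idea of Bonnet, Brettell, Kwon and Marx [5, Section 3]. When chordal graphs are glued together, chordality of the result amounts to a local condition plus *acyclicity of an auxiliary graph*, so methods for Feedback Vertex Set apply. Włodarczyk [17] used one such auxiliary graph per separator to solve Chordal Vertex Deletion in time single-exponential in treewidth.

We combine these acyclicity conditions in one graph $\Gamma$ on the maximal cliques of $G$. Solutions correspond to spanning trees of $\Gamma$. From $\Gamma$ we extract a list of vertices, a constant fraction of which lies in a minimum solution. The main obstacle is the presence of *hubs*, such as the centre of a wheel, whose cliques span a cycle of $\Gamma$. Section 3 finds an induced subgraph in which the hubs carry few independent cycles. Section 5 builds the list there, using a rank argument.

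Several ingredients are known. Removing induced four-cycles to bound the number of maximal cliques is used in [1]. Our minimal supports are the minimal join graphs of constraint satisfaction [13]. Sections 6 and 7 follow the sampling [4, 8] and local-ratio [3] methods developed for Feedback Vertex Set and its relatives.

We use two classical facts without proof.

* **(F1)** A graph with no induced $C_4$ has $O(n^2)$ maximal cliques [7], and they can be listed in polynomial time [16].
* **(F2)** Intersection graphs of subtrees of a tree are chordal. Conversely, a nonempty chordal graph has a *clique tree*: a tree on its maximal cliques in which the cliques containing any given vertex form a subtree [10].

The *cycle rank* of a connected multigraph with $a$ nodes and $b$ edges is $b-a+1$.

## 2. Supports

In Sections 2–5, $G$ has no induced $C_4$. Its maximal cliques are called *nodes*, and the word *vertex* always refers to $G$. The node set stays fixed when we pass to subsets of $V$.

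For a graph $\Gamma$ on the nodes and $A\subseteq V$, let $\Gamma_A$ be the subgraph induced by the nodes containing $A$. Write $\Gamma_v$ for $\Gamma_{\{v\}}$.

For $U\subseteq V$, call $\Gamma$ a *$U$-support* if $\Gamma_A$ is connected or empty for every $A\subseteq U$. Taking $A=\emptyset$ shows that supports are connected. The complete graph on the nodes is a $U$-support, and a $U$-support is also a $U'$-support for every $U'\subseteq U$. A $U$-support is *minimal* if deleting any edge destroys this property.

The *label* of an edge $e=xy$ is
$$K(e)=K_U(e)=x\cap y\cap U.$$
For $A\subseteq U$, the edge $e$ lies in $\Gamma_A$ exactly when $A\subseteq K(e)$, and then $\Gamma_{K(e)}\subseteq\Gamma_A$. Hence $e$ can be deleted from a $U$-support exactly when it lies on a cycle of $\Gamma_{K(e)}$. So a minimal $U$-support can be found inside any $U$-support in polynomial time. It satisfies:

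> **(M)** No edge $e$ lies on a cycle all of whose labels contain $K(e)$.

**Lemma 3.** All minimal $U$-supports have the same cycle rank, denoted $\beta(U)$. Moreover, $\beta(U)=0$ if and only if $G[U]$ is chordal.

*Proof.* Let $\Gamma$ be a minimal $U$-support, and fix $A\subseteq U$ contained in some node. On the nodes containing $A$, take the equivalence relation generated by the pairs $x,y$ with $x\cap y\cap U\supsetneq A$. It does not depend on $\Gamma$.

Each such pair is connected in $\Gamma_{x\cap y\cap U}$. So the classes are exactly the components of $\Gamma_A$ after deleting the edges with label $A$. Contract each class in $\Gamma_A$, keeping the edges with label $A$. The result is connected, and by (M) all its edges are bridges. Thus the number of edges with label $A$ is the number of classes minus one. Summing over $A$ proves the first claim.

If a tree $T$ is a $U$-support, then $G[U]$ is the intersection graph of the subtrees $T_v$, $v\in U$. It is therefore chordal.

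Conversely, let $G[U]$ be chordal. The case $U=\emptyset$ is trivial. Otherwise, for each maximal clique $Q$ of $G[U]$, choose a node $x_Q\supseteq Q$. These nodes are distinct because $x_Q\cap U=Q$. Join them as in a clique tree of $G[U]$. Attach every other node $x$ as a leaf to some $x_Q$ with $Q\supseteq x\cap U$. In the resulting tree $T$, each $T_v$ with $v\in U$ is connected. A nonempty intersection of subtrees is connected, so $T$ is a $U$-support. Being a tree, it is minimal. ∎

A spanning tree $T$ of a $U$-support *certifies* $S\subseteq V$ if $T_v$ is connected for every $v\in U\setminus S$. Edges of the support outside $T$ are *omitted*.

**Lemma 4.** Let $\Gamma$ be a $U$-support. Then $G[U\setminus S]$ is chordal if and only if some spanning tree of $\Gamma$ certifies $S$. If $T$ certifies $S$ and omits $e$, then every label on the fundamental cycle of $e$ contains $K(e)\setminus S$.

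*Proof.* If $G[U\setminus S]$ is chordal, a minimal $(U\setminus S)$-support inside $\Gamma$ is a tree by Lemma 3, and it certifies $S$. The converse follows from (F2). If $v\in K(e)\setminus S$, the subtree $T_v$ contains both ends of $e$, and hence the tree path between them. ∎

## 3. An induced subgraph whose hubs carry few cycles

Given a minimal $U$-support $\Gamma$, call $v\in U$ a *hub* if $\Gamma_v$ contains a cycle. A set of nodes *covers* a vertex set if their union contains it.

The hubs can be covered by at most $\beta(U)$ nodes. Indeed, fix a spanning tree of $\Gamma$ and take one end of each omitted edge. Every cycle contains one of these nodes.

**Lemma 5.** Suppose $G$ is not chordal. In polynomial time one can find $U\subseteq V$, a minimal $U$-support $\Gamma$ with hub set $H$, and a nonempty node set $P$, such that
$$\beta(U)\ge1,\qquad \beta(H)\le\beta(U)/6,$$
and one of the following holds:

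* **Type I:** $U=V$ and $|P|=1$.
* **Type II:** $P$ covers $U$ and $|P|\le6\beta(U)$.

*Proof.* We maintain all the conditions except $\beta(H)\le\beta(U)/6$. Start with $U=V$ and any single node. While $\beta(H)>\beta(U)/6$, we replace $U$ by a proper subset of Type II and recompute $\Gamma$ and $H$. There are at most $n$ such steps.

*Case 1: $H\ne U$.* Replace $U$ by $H$. We have $\beta(H)\ge1$, and $H$ is covered by at most $\beta(U)<6\beta(H)$ nodes.

*Case 2: $H=U$.* Since $G[U]$ is not chordal, it has two nonadjacent vertices $u_1,u_2$. For $i=1,2$, let $U_i=U\setminus\{u_i\}$, and let $\Gamma^i\subseteq\Gamma$ be a minimal $U_i$-support.

Let $v\in U\setminus N[u_i]$ and let $e$ be an edge of $\Gamma_v$. The clique $K_U(e)$ contains $v$, so it lies in $U_i$. By (M), $e$ is a bridge of $\Gamma_{K_U(e)}$, so $e$ must belong to $\Gamma^i$. Hence $\Gamma^i_v=\Gamma_v$, and $v$ is a hub of $\Gamma^i$.

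It follows that $U\setminus N[u_i]$ is covered by at most $\beta(U_i)$ nodes. This set is nonempty, so $\beta(U_i)\ge1$. The remaining vertices of $U$ are common neighbours of $u_1$ and $u_2$. They form a clique because $G$ has no induced $C_4$, so one node covers them. Thus $U$ is covered by at most
$$\beta(U_1)+\beta(U_2)+1\le3\max_i\beta(U_i)$$
nodes. Replace $U$ by a set $U_i$ attaining the maximum. ∎

## 4. Segments

### 4.1 Segments of a multigraph

Let $M$ be a connected multigraph of cycle rank $r\ge1$, with loops allowed. Let $P$ be a nonempty set of its nodes. The *core* of $M$ is obtained by repeatedly deleting nodes of degree one. Every node has a unique nearest core node, its *projection*.

*Mark* the projections of the nodes in $P$, and all nodes of degree at least three in the core. The marked nodes divide the core into edge-disjoint *segments*. A segment is a path with marked ends and no marked inner node, where we allow the two ends to coincide.

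* **(S1)** A path between core nodes stays in the core. Every cycle, and every path between marked nodes, is a union of whole segments.
* **(S2)** There are at most $3r-3+|P|$ segments.
* **(S3)** A spanning tree omits $r$ edges, and they lie in $r$ different segments.

Property (S1) is immediate. For (S2), the sum of $\deg-2$ over the core is $2r-2$, so at most $2r-2+|P|$ nodes are marked. The number of segments exceeds the number of marked nodes by $r-1$. For (S3), the fundamental cycle of an omitted edge contains its whole segment and no other omitted edge.

An edge set is *even* if it gives every node even degree.

**Lemma 6.** Let $M$ be a connected multigraph of cycle rank $\gamma\ge0$. There are at most $3\gamma$ edge sets, called *corridors*, and for each edge $f$ at most two edge sequences starting with $f$, called its *rays*, such that:

1. Every even edge set is a disjoint union of corridors.
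2. Every path is an edge-disjoint union of corridors and at most two directed subpaths, called its *arms*. For each edge $f$ of an arm, the part of the arm from $f$ onwards is an initial part of a ray of $f$.

Corridors, rays and arms can be computed in polynomial time.

*Proof.* If $\gamma=0$, root the tree. The ray of an edge runs from that edge to the root. Split a path at its node nearest the root, and direct both parts towards that node.

If $\gamma\ge1$, the corridors are the segments of $M$ for a one-node set $P$. The bound follows from (S2) and statement 1 from (S1).

The two rays of a core edge follow its corridor, one in each direction, to the end. A ray of any other edge first runs to the core. If it arrives at a marked node, it stops. Otherwise it follows the corridor it has reached, in either direction, to the end.

If a path contains a marked node, its arms run from each end to the first marked node encountered. The rest is a union of corridors by (S1). Otherwise, split the path at a node of minimum distance to the core, and direct both parts towards that node. In each case an arm first moves towards the core and then possibly along one corridor. This gives statement 2. ∎

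### 4.2 Segments of the support

Fix $U,\Gamma,H,P$ from Lemma 5, and put $\beta=\beta(U)$ and $\gamma=\beta(H)$. From now on, *core*, *marked* and *segment* refer to $\Gamma$ and $P$. For a segment $\sigma$ and an edge $e$ of $\sigma$, define
$$\tau(\sigma)=\bigcap_{f\in\sigma}K(f),\qquad \lambda(\sigma)=\tau(\sigma)\cap H,\qquad D(e)=K(e)\setminus\tau(\sigma).$$
By Lemma 4 and (S1),
$$\text{if $T$ certifies $S$ and omits $e$, then } D(e)\subseteq S. \tag{1}$$

A vertex of $U$ is *anchored* if it belongs to a marked node, and *floating* otherwise. By (S1), the part of $\Gamma_v$ in the core is connected or empty. This has two consequences for a segment $\sigma$ with consecutive edges $e_1,\dots,e_m$.

* **(A)** An anchored vertex in $K(e_i)$ lies in all of $K(e_1),\dots,K(e_i)$, or in all of $K(e_i),\dots,K(e_m)$.
* **(B)** A floating vertex in $K(e_i)$ is not in $\tau(\sigma)$. The core edges whose labels contain it form a subpath of $\sigma$.

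There are three kinds of segment.

* $\sigma$ is *loose* if $D(e)\neq\emptyset$ for all its edges $e$.
* $\sigma$ is *easy* if it is not loose and $\tau(\sigma)\not\subseteq H$.
* $\sigma$ is *hard* otherwise. It then has an edge $e$ with $K(e)=\tau(\sigma)=\lambda(\sigma)$.

An edge $e$ of a loose segment is a *middle edge* if all vertices of $D(e)$ are floating.

In Type II there are no middle edges. To see this, let $v$ lie in the label of a core edge. The connected graph $\Gamma_v$ contains a core node and a node of $P$, so it contains the projection of the latter. Thus $v$ is anchored.

## 5. The list lemma

A *list* is a multiset of vertices. For a list $\Lambda$, let $\Lambda(S)$ be the number of its entries that lie in $S$, counted with multiplicity.

**Lemma 7.** In polynomial time one can construct a list $\Lambda$, with $|\Lambda|\le8\beta$ in Type I and $|\Lambda|\le20\beta$ in Type II, that has the following property. If a spanning tree $T$ of $\Gamma$ certifies $S$ and omits $\mu(T)$ middle edges, then
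$$\Lambda(S)+\mu(T)\ \ge\ \beta-3\gamma\ \ge\ \beta/2.$$

*Proof.*

**Step 1: ears.** Let $\Gamma^*$ be the multigraph on the marked nodes whose edges are the segments. Choose a minimal $H$-support $\Delta\subseteq\Gamma$. Let $\Delta^*$ be the spanning subgraph of $\Gamma^*$ formed by the segments wholly contained in $\Delta$.

By (S1), $\Delta^*$ is connected and its cycles correspond to those of $\Delta$. So it has cycle rank $\gamma$. Call the $\beta-\gamma$ segments outside $\Delta^*$ *ears*. Apply Lemma 6 to $\Delta^*$. Its corridors, rays and arms consist of segments.

Both ends of an ear $g$ contain $\lambda(g)$, so they are joined by a path in $\Delta_{\lambda(g)}$. By (S1), this gives a path $Q_g$ in $\Delta^*$, which has no edges if $g$ is a loop. The cycle $C_g=\{g\}\cup Q_g$ of $\Gamma^*$ satisfies
$$\lambda(g)\subseteq\lambda(\sigma)\quad\text{for every }\sigma\in C_g. \tag{2}$$
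Moreover,
$$\lambda(g)\subsetneq\lambda(\sigma)\quad\text{for every hard }\sigma\in C_g. \tag{3}$$
Otherwise $\sigma$ would contain an edge with label exactly $\lambda(g)$, and $C_g$ would contradict (M). In particular, no ear is hard.

**Step 2: the list.** Say that a vertex $v$ *spans* a sequence of segments if $v\in\lambda(\sigma)$ for each of them. Make the following entries, skipping any for which there is no candidate vertex.

* **(L1)** For each loose segment $\sigma$ and each of its two ends: a vertex outside $\tau(\sigma)$ that lies in the labels of the longest run of consecutive edges starting at that end.
* **(L2)** For each easy segment $\sigma$: a vertex of $\tau(\sigma)\setminus H$.
* **(L3)** For each hard segment $\sigma$ and each of its rays $\rho$: a vertex of $\lambda(\sigma)$ for which the longest initial part of $\rho$ that it spans is as *short* as possible.
* **(L4)** For each ear $g$ and each arm $\alpha$ of $Q_g$: a vertex of $H\setminus\lambda(g)$ that spans as *long* a final part of $\alpha$ as possible.

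Rules (L1)–(L3) make at most two entries per segment. Rule (L4) makes at most $2\beta$ entries. By (S2), there are at most $3\beta$ segments in Type I and at most $9\beta$ in Type II. This gives the size bounds.

**Step 3: a matching.** Let $T$ certify $S$. Let $X$ be the set of segments containing an omitted edge, so $|X|=\beta$ by (S3). Give each segment the *level*
$$\ell(\sigma)=|\lambda(\sigma)\setminus S|.$$
For an ear $g$, let $W_g$ consist of $g$ and the segments on the arms of $Q_g$.

*Claim.* There are at least $\beta-3\gamma$ pairs $(g,\sigma)$, with distinct ears $g$ and distinct segments $\sigma$, such that $\sigma\in W_g\cap X$ and $\ell(\sigma)=\ell(g)$.

View sets of segments as vectors over $\mathbb F_2$. Let $\mathcal Y$ consist of the corridors and the sets $W_g$. For $Y\in\mathcal Y$, put
$$\ell(Y)=\min_{\sigma\in Y}\ell(\sigma),\qquad \widehat Y=\{\sigma\in Y\cap X:\ell(\sigma)=\ell(Y)\}.$$
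By (2), $\ell(W_g)=\ell(g)$. We show that the vectors $\widehat Y$ generate $\mathbb F_2^X$.

Fix $\sigma\in X$, and let $j=\ell(\sigma)$. Let $F$ be the fundamental cycle of the omitted edge of $\sigma$, viewed as a set of segments. Then $F\cap X=\{\sigma\}$. By Lemma 4, every segment of $F$ has level at least $j$. By (2), the same holds for $C_g$ whenever $g$ is an ear in $F$. The set
$$F+\sum_{\text{ears }g\in F}C_g$$
is even, contains no ear, and has only segments of level at least $j$. By Lemma 6, it is a disjoint union of corridors. Each $C_g$ is also the disjoint union of $W_g$ and some corridors. Hence $F$ is a sum of sets $Y\in\mathcal Y$ with $\ell(Y)\ge j$.

Restrict this identity to the segments of $X$ that have level exactly $j$. The set $F$ becomes $\{\sigma\}$. A summand $Y$ becomes $\widehat Y$ if $\ell(Y)=j$, and becomes empty otherwise. So $\{\sigma\}$ is a sum of vectors $\widehat Y$, as required.

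There are at most $3\gamma$ corridors. Therefore the matrix with rows $\widehat W_g$ and columns indexed by $X$ has rank at least $\beta-3\gamma$. Take a nonsingular square submatrix of that order. A nonzero term of its determinant gives the pairs, proving the claim.

**Step 4: every pair contributes.** Let $(g,\sigma)$ be one of the pairs, and let $e$ be the omitted edge of $\sigma$. We show that one of the following holds:

* $e$ is a middle edge;
* an entry made for $\sigma$ by (L1)–(L3) lies in $S$;
* an entry made for $g$ by (L4) lies in $S$.

Different pairs then contribute different entries or different middle edges, which proves the lemma.

*Suppose $\sigma$ is loose* and $e$ is not a middle edge. Then $D(e)$ contains an anchored vertex. By (A), this vertex lies in all labels from one end of $\sigma$ up to and including $e$. So does the (L1) entry for that end. This entry is in $D(e)$, and hence in $S$ by (1).

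*Suppose $\sigma$ is easy*, with (L2) entry $v$. If $v\notin S$, then by Lemma 4 the fundamental cycle of $e$ lies in $\Gamma_v$. This is impossible because $v$ is not a hub.

*Suppose $\sigma$ is hard.* By (3) and $\ell(\sigma)=\ell(g)$,
$$\emptyset\ne\lambda(\sigma)\setminus\lambda(g)\subseteq S. \tag{4}$$
In particular $\sigma\ne g$, so $\sigma$ lies on an arm $\alpha$ of $Q_g$. Let $\alpha'$ be the part of $\alpha$ from $\sigma$ onwards. It is an initial part of a ray $\rho$ of $\sigma$. Let $a\in\lambda(\sigma)$ be the (L3) entry for $\sigma$ and $\rho$.

If $a\notin\lambda(g)$, then $a\in S$ by (4).

If $a\in\lambda(g)$, then $a$ spans $\alpha'$ by (2). By the choice of $a$, every vertex of $\lambda(\sigma)$ spans $\alpha'$. By (4), one of these vertices lies in $H\setminus\lambda(g)$. Hence the (L4) entry $b$ for $g$ and $\alpha$ exists and also spans $\alpha'$. Thus $b\in\lambda(\sigma)\setminus\lambda(g)\subseteq S$. ∎

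## 6. The single-exponential algorithm

From now on $G$ is an arbitrary graph.

**Proposition 8.** Given a non-chordal graph $G$, one can compute in polynomial time a nonempty list $\Lambda'$ such that some minimum-size solution $S$ satisfies $\Lambda'(S)\ge|\Lambda'|/40$.

*Proof.* If $G$ has an induced $C_4$, list its four vertices. Otherwise apply Lemmas 5 and 7. By Lemma 4, every solution of $G$ is certified by a spanning tree of $\Gamma$.

In Type II there are no middle edges. So every solution $S$ satisfies $\Lambda(S)\ge\beta/2\ge|\Lambda|/40$, and we take $\Lambda'=\Lambda$.

In Type I we have $U=V$. In each segment $\sigma$ that has middle edges, choose a middle edge $e_\sigma$ minimizing $|D(e_\sigma)|$. Obtain $\Lambda'$ from $\Lambda$ by adding one vertex from each $D(e_\sigma)$. Then $|\Lambda'|\le11\beta$.

Let $S$ be a minimum solution, certified by $T$. Suppose that $T$ omits a middle edge $e\ne e_\sigma$ of a segment $\sigma$. Put
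$$T'=T+e-e_\sigma,\qquad S'=(S\setminus D(e))\cup D(e_\sigma).$$
The edge $e_\sigma$ lies on the fundamental cycle of $e$, so $T'$ is a spanning tree. By (1), $|S'|\le|S|$. To check that $T'$ certifies $S'$, let $v\notin S'$. In particular, $v\notin D(e_\sigma)$. There are three cases.

* If $v\in S$, then $v\in D(e)$, so $v$ is floating and $v\notin K(e_\sigma)$. By (B) and (S3), $T'$ omits no edge of $\Gamma_v$. Hence $T'_v=\Gamma_v$ is connected.
* If $v\notin S$ and $v\notin K(e_\sigma)$, then $T'_v$ contains $T_v$ as a spanning subgraph, so it is connected.
* If $v\notin S$ and $v\in K(e_\sigma)$, then $v\in\tau(\sigma)$. By Lemma 4, the fundamental cycle of $e$ lies in $T_v+e$. Hence $T'_v=T_v+e-e_\sigma$ is connected.

By Lemma 4, $S'$ is again a minimum solution. Repeating this exchange gives a minimum solution $S$ and a certifying tree $T$ whose omitted middle edges all have the form $e_\sigma$. By (1) and Lemma 7,
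$$\Lambda'(S)\ge\Lambda(S)+\mu(T)\ge\beta/2\ge|\Lambda'|/22. \qquad ∎$$

**Proof of Theorem 1.** Let $\mathrm{opt}(G)$ be the minimum size of a solution. If $Z$ is contained in a minimum solution, then $\mathrm{opt}(G-Z)=\mathrm{opt}(G)-|Z|$.

*Randomized algorithm.* While the graph is not chordal, delete a uniformly random entry of $\Lambda'$, for at most $k$ steps. Each step lowers the optimum with probability at least $1/40$. So if $\mathrm{opt}(G)\le k$, a run finds a solution with probability at least $40^{-k}$. Repeat $O(40^k)$ times.

*Deterministic algorithm.* Order the distinct vertices of $\Lambda'$ as $v_1,\dots,v_r$, with multiplicities $m_1\ge\dots\ge m_r>m_{r+1}=0$. Break ties by a fixed rule. Let $S$ be as in Proposition 8, and let $s_j=|S\cap\{v_1,\dots,v_j\}|$. Then
$$\sum_{j=1}^r(m_j-m_{j+1})\left(s_j-\frac j{40}\right)=\Lambda'(S)-\frac{|\Lambda'|}{40}\ge0.$$
So $s_j\ge j/40$ for some $j\in\{1,\dots,r\}$.

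Consider the following procedure, driven by a bit string. While the graph is not chordal, perform a round:

1. Compute $v_1,\dots,v_r$.
2. Read new bits $b_1,b_2,\dots$ until the first $j\ge1$ with $b_1+\dots+b_j\ge j/40$. Abort if the bits or the vertices run out.
3. Delete the vertices $v_i$ with $i\le j$ and $b_i=1$.

Suppose that in each round the bits indicate membership in that round's minimum solution $S$. Then a round deleting $t$ vertices reads at most $40t$ bits and lowers the optimum by $t\ge1$. So some successful string has $\mathrm{opt}(G)$ ones and length at most $40\,\mathrm{opt}(G)$.

If $\mathrm{opt}(G)\le k$, this string can be padded to have length $40k$ and exactly $k$ ones. We try all
$$\binom{40k}{k}\le(40e)^k\le109^k$$
such strings. Each run takes polynomial time and deletes at most $k$ vertices. ∎

**Remark.** By monotone local search [9, Theorem 2], a $c^kn^{O(1)}$-time algorithm for vertex deletion to a polynomial-time recognizable hereditary class gives a $(2-1/c)^{n+o(n)}$-time algorithm. So Theorem 1 also finds a largest induced chordal subgraph in deterministic time $O(1.991^n)$.

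## 7. The approximation algorithm

**Proposition 9.** Given a non-chordal graph $G$, one can compute in polynomial time a nonempty list $\Pi$ such that $\Pi(S')\le40\,\Pi(S)$ for every inclusion-minimal solution $S'$ and every solution $S$.

*Proof.* If $G$ has an induced $C_4$, list its four vertices. Otherwise apply Lemmas 5 and 7. In Type II take $\Pi=\Lambda$, since $\Lambda(S')\le20\beta$ and $\Lambda(S)\ge\beta/2$.

In Type I, choose for each segment $\sigma$ an inclusion-minimal vertex set $R_\sigma$ that meets $D(e)$ for every middle edge $e$ of $\sigma$. Obtain $\Pi$ by adding all the sets $R_\sigma$ to $\Lambda$.

Let $S$ be a solution, certified by $T$. By (1), each omitted middle edge puts a vertex of the corresponding $R_\sigma$ in $S$. So
$$\Pi(S)\ge\Lambda(S)+\mu(T)\ge\beta/2.$$

The vertices of $R_\sigma$ are floating, so by (B) they correspond to subpaths of $\sigma$. Among three subpaths with a common edge, one lies in the union of the other two. By minimality of $R_\sigma$, every label on $\sigma$ therefore contains at most two vertices of $R_\sigma$.

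Now let $S'$ be an inclusion-minimal solution, certified by $T'$. The set of vertices $v$ with $T'_v$ disconnected is contained in $S'$. It is a solution by Lemma 4, so it equals $S'$. Since each $\Gamma_v$ is connected, every vertex of $S'$ lies in the label of an omitted edge. For a vertex of $R_\sigma$, that edge lies in $\sigma$ by (B). There are $\beta$ omitted edges, so $\sum_\sigma|R_\sigma\cap S'|\le2\beta$. Hence
$$\Pi(S')\le8\beta+2\beta\le20\,\Pi(S). \qquad ∎$$

**Proof of Theorem 2.** Define a recursive algorithm $\mathcal A(G,w)$ as follows.

1. If $G$ is chordal, return $\emptyset$.
2. Otherwise, if some vertex $v$ has $w(v)=0$, compute $Z=\mathcal A(G-v,w)$. Return $Z$ if it is a solution of $G$, and $Z\cup\{v\}$ if it is not.
3. Otherwise, let $p(v)$ be the multiplicity of $v$ in the list $\Pi$ of Proposition 9. Put $t=\min\{w(v)/p(v):p(v)>0\}$, and return $\mathcal A(G,w-tp)$.

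Step 3 keeps the weights nonnegative and creates a vertex of weight zero. So there are at most $2n+1$ calls. Each use of step 3 multiplies a common denominator of the weights by a polynomially bounded integer. The running time is therefore polynomial.

We prove by induction on the recursion that the output $S'$ is an inclusion-minimal solution, and that $w(S')\le40\,w(S)$ for every solution $S$. Step 1 is clear.

In step 2, the output is a solution. No vertex of $Z$ can be dropped, because $Z$ is minimal for $G-v$, and $v$ is added only when needed. Since $S\setminus\{v\}$ is a solution of $G-v$, we get $w(S')=w(Z)\le40\,w(S)$.

In step 3, induction shows that $S'$ is a minimal solution with $(w-tp)(S')\le40\,(w-tp)(S)$. Proposition 9 gives $tp(S')\le40\,tp(S)$. Adding the two inequalities completes the proof. ∎

## References

1. A. Agrawal, D. Lokshtanov, P. Misra, S. Saurabh, M. Zehavi. Polylogarithmic approximation algorithms for weighted-$\mathcal F$-deletion problems. arXiv:1707.04908.
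2. J. Ahn, E. J. Kim, E. Lee. Towards constant-factor approximation for chordal/distance-hereditary vertex deletion. *Algorithmica* 84, 2022.
3. V. Bafna, P. Berman, T. Fujito. A 2-approximation algorithm for the undirected feedback vertex set problem. *SIAM J. Discrete Math.* 12, 1999.
4. A. Becker, R. Bar-Yehuda, D. Geiger. Randomized algorithms for the loop cutset problem. *J. Artificial Intelligence Research* 12, 2000.
5. É. Bonnet, N. Brettell, O. Kwon, D. Marx. Generalized feedback vertex set problems on bounded-treewidth graphs: chordality is the key to single-exponential parameterized algorithms. arXiv:1704.06757.
6. Y. Cao, D. Marx. Chordal editing is fixed-parameter tractable. *Algorithmica* 75, 2016.
7. M. Farber. On diameters and radii of bridged graphs. *Discrete Math.* 73, 1989.
8. F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
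9. F. V. Fomin, S. Gaspers, D. Lokshtanov, S. Saurabh. Exact algorithms via monotone local search. arXiv:1512.01621.
10. F. Gavril. The intersection graphs of subtrees in trees are exactly the chordal graphs. *J. Combin. Theory Ser. B* 16, 1974.
11. S. Guillemot. Towards a faster parameterized algorithm for Chordal Vertex Deletion. arXiv:2611.28948.
12. B. M. P. Jansen, M. Pilipczuk. Approximation and kernelization for chordal vertex deletion. arXiv:1605.03001.
13. P. Janssen, P. Jégou, B. Nouguier, M.-C. Vilarem. A filtering process for general constraint-satisfaction problems: achieving pairwise-consistency using an associated binary representation. IEEE Workshop on Tools for Artificial Intelligence, 1989.
14. E. J. Kim, O. Kwon. Erdős–Pósa property of chordless cycles and its applications. *J. Combin. Theory Ser. B* 145, 2020.
15. D. Marx. Chordal deletion is fixed-parameter tractable. *Algorithmica* 57, 2010.
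16. S. Tsukiyama, M. Ide, H. Ariyoshi, I. Shirakawa. A new algorithm for generating all the maximal independent sets. *SIAM J. Comput.* 6, 1977.
17. M. Włodarczyk. Tight bounds for chordal/interval vertex deletion parameterized by treewidth. ICALP 2023; arXiv:2305.03440.
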